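\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R} \def\Z{\mathbb Z} \def\Q{\mathbb Q} \def\H{\mathbb H}
\def\p{\mathbf p} \def\q{\mathbf q} \def\eps{\varepsilon}

\begin{document}

\title{On Hurwitz constants of Fuchsian groups with rational entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no algorithm decides whether the Hurwitz constant of a Fuchsian
group, given by generators with rational entries, is equal to $1$. This holds
already for a rational one-parameter family of once-punctured surfaces of
fixed genus. The proof simulates a register machine by geodesics avoiding a
family of horoballs, with multiplication carried out by pairs of continued
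fractions that agree to a high order.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a discrete subgroup of $SL(2,\R)$, containing $-I$, such that
the quotient of the upper half-plane $\H$ by $\Gamma$ has finite area and a
single cusp, represented by $\infty$. Let $V$ be the set of first columns of
elements of $\Gamma$. The points $a/c$, $(a,c)\in V$, take the place of the
rational numbers, and for any other real number $\xi$ we put
$$\mu(\xi)=\liminf_{(a,c)\in V,\ |c|\to\infty} c^2\Big|\xi-\frac ac\Big|.$$
The values of $\mu$ form the {\it Lagrange spectrum} of $\Gamma$, and
$h(\Gamma)=\sup_\xi\mu(\xi)$ is its {\it Hurwitz constant}. Hurwitz's theorem
says that $h(SL(2,\Z))=1/\sqrt5$. In this paper we show that the problem of
determining $h(\Gamma)$ has no algorithmic solution.

The problem goes back to Lehner \cite{L} and Rankin \cite{R}, who obtained
bounds for $h(\Gamma)$. It has been solved for once-punctured tori
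\cite{S}, \cite{HP}, for the Hecke groups \cite{HS}, and for a number of other
groups (see \cite{V}). Hubert, Marchese and Ulcigrai \cite{HMU} raise the
corresponding question for invariant loci of translation surfaces, and it has
been answered for strata \cite{BD} and for a particular Teichm\"uller curve
\cite{HLMU}. In these cases the constant is given by an explicit algebraic
expression. As far as we are aware it has not been known whether some
procedure yields such an expression for every $\Gamma$. The following theorem
rules this out.

\begin{theorem}\label{main}
Let $E$ be a recursively enumerable set of nonnegative integers. For every
sufficiently large $g$ there exist an integer $\Lambda\geq2$ and finitely many
matrices in $SL(2,\Q(\theta))$ which, for each $\theta\in[0,1/\Lambda]$,
generate a group $\Gamma_\theta$ as above, uniformizing a surface of genus $g$
with one puncture, such that for $\theta_k=\Lambda^{-2^k}$ the following
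holds:

i) if $k\notin E$ then $h(\Gamma_{\theta_k})=1$;

ii) if $k\in E$ then $h(\Gamma_{\theta_k})>1$.

\noindent In particular, for each sufficiently large $g$, no algorithm
decides whether $h(\Gamma)=1$ when it is given rational matrices generating
the group $\Gamma$ of a once-punctured surface of genus $g$.
\end{theorem}

\begin{remark}{\rm
Some authors normalize the cusp to have width $1$. This multiplies $h(\Gamma)$
by the width, which in our family is a rational function of $\theta$, so the
undecidability is not affected. It also follows from the theorem that, given
any sound recursively axiomatized theory, there is a group with rational
entries for which the equality $h(\Gamma)=1$ is true but not provable;
otherwise the complement of every $E$ would be recursively enumerable.
}\end{remark}

\begin{remark}{\rm
In genus one $h(\Gamma)$ is an explicit function of the length of the shortest
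simple closed geodesic \cite{HP}. Taking $E$ to be the set of even numbers we
see that in large genus $h$ is not a semialgebraic function of the generators.
Moreira \cite{Mo} has shown that the extreme value of a typical dynamical
Lagrange spectrum of a horseshoe is isolated, and this is also the case in
\cite{BD} and \cite{HLMU}. For the group $\Gamma_0$ it can fail; see
Corollary~\ref{nonisolated}.
}\end{remark}

\begin{remark}{\rm
The theorem concerns the exact value of $h(\Gamma)$, and not its numerical
approximation. We do not estimate the genus. The groups are not claimed to be
arithmetic, and the question is left open for subgroups of finite index in
$SL(2,\Z)$ and for the spectra of \cite{HMU}.
}\end{remark}

The surfaces we construct contain several closed geodesics with value exactly
$1$. A geodesic with a larger value has to travel from one of these to
another, and we use the number of turns it makes around each as a counter.
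Horoballs placed along the way compare successive counters (\S3), and can also
force one counter to be a given multiple of another (\S4). The registers of a
machine are then stored as exponents of primes in the counter (\S5), following
Minsky \cite{Mi} and Conway \cite{C}. The surface is closed up (\S2) by means
of the decorated ideal triangles of Penner \cite{P}.

\section{Forms, horoballs and surfaces with one cusp}

To the geodesic in $\H$ with endpoints $\xi$ and $\eta$ we attach the binary
quadratic form
$$Q(a,c)=\frac{(a-\xi c)(a-\eta c)}{\xi-\eta},$$
with $Q(a,c)=c(a-\xi c)$ if $\eta=\infty$; only $|Q|$ will matter. To a
nonzero vector $v=(a,c)$ we attach the closed horoball $D_v$ with base point
$a/c$ and Euclidean radius $1/c^2$, with $D_v=\{{\rm Im}\,z\geq a^2/2\}$ if
$c=0$. We call $D_v$ {\it rational} if $v\in\Q^2$. Both assignments are
equivariant under $SL(2,\R)$. Taking $v=(1,0)$ one sees that $\log|Q(v)|$ is
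the signed distance from the geodesic to $D_v$. In particular the geodesic
misses $D_v$ if and only if $|Q(v)|>1$.

Write $\phi=\sqrt{|Q|}$. If the geodesic separates the base points of $v$ and
$v'$ then $Q(v)Q(v')<0$ and
\begin{equation}\label{cross}
|\det(v,v')|\geq2\phi(v)\phi(v').
\end{equation}
If $Q$ has no nontrivial zero on the cone spanned by $v$ and $v'$ then
\begin{equation}\label{concave}
\phi(xv+x'v')\geq x\phi(v)+x'\phi(v')\quad\mbox{for all }x,x'\geq0.
\end{equation}
Both are elementary inequalities once $Q$ is written as the product of the two
coordinates.

For $\Gamma$ and $V$ as in \S1 let $m(Q)=\inf_{v\in V}|Q(v)|$. The next
proposition is standard, and we include the short proof.

\begin{proposition}\label{lagrange}
i) If $Q$ is attached to the axis of a hyperbolic element of $\Gamma$, and
$\xi$ is an endpoint of the axis, then $\mu(\xi)=m(Q)$.

ii) For every $\xi$ which is not a cusp there is a geodesic whose form
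satisfies $m(Q)\geq\mu(\xi)$.
\end{proposition}

\proof i) In computing $\mu(\xi)$ only sequences with $a/c\to\xi$ matter, and
along these $c^2|\xi-a/c|/|Q(a,c)|\to1$. So $\mu(\xi)\geq m(Q)$. Applying the
powers of the hyperbolic element to any $v\in V$ gives such a sequence on
which $|Q|$ is constant, and the reverse inequality follows.

ii) Let $Q_\xi(a,c)=c(a-\xi c)$. The vertical ray towards $\xi$ returns
infinitely often to a compact part of the surface. Hence there are
$\gamma_j\in\Gamma$ such that $\gamma_j(i)\to\xi$ and $Q_\xi\circ\gamma_j$
converges to the form $Q$ of a geodesic. Let $t<\mu(\xi)$. Since $V$ is
discrete and the nonzero values of $|c|$ on $V$ are bounded below, only
finitely many $v\in V$ satisfy $|Q_\xi(v)|<t$. For a fixed $v\in V$ the
sequence $\gamma_jv$ takes no value infinitely often, as otherwise infinitely
many $\gamma_j(i)$ would lie on one horocycle based at a cusp. Therefore
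$|Q(v)|\geq t$. \qed

\medskip
By a {\it Schottky group} we mean a finitely generated discrete subgroup $H$
of $SL(2,\R)$, containing $-I$, such that $H/\{\pm I\}$ is free of rank at
least two and has no parabolic elements. An {\it $H$-geodesic} is a geodesic
with both endpoints in the limit set of $H$. The following proposition lets us
work with $H$ and with horoballs of our own choice.

\begin{proposition}\label{closing}
Let $H\subset SL(2,\Q)$ be a Schottky group. Let $v_1,\dots,v_l\in\Q^2$ have
base points outside the limit set and in distinct $H$-orbits, let
$c_1,\dots,c_l\in\Q$, and let $W_\theta$ be the union of the orbits
$H(1+c_j\theta)v_j$. For every sufficiently large $g$ there exist $\theta^*>0$
and finitely many matrices in $SL(2,\Q(\theta))$ which, for
$0\leq\theta\leq\theta^*$, generate the group $\Gamma_\theta\supset H$ of a
once-punctured surface of genus $g$, such that $W_\theta$ lies in a single
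orbit $V_\theta$ of vectors based at cusps, and:

i) a geodesic with $\inf_{V_\theta}|Q|>1$ is $\Gamma_\theta$-equivalent to an
$H$-geodesic;

ii) for an $H$-geodesic, $|Q(v)|\geq4\min\{1,\inf_{W_\theta}|Q|\}$ for all
$v\in V_\theta\setminus W_\theta$.
\end{proposition}

\proof Choose a compact subset $C$ of the complement of the limit set in
$\R\cup\{\infty\}$ whose interior meets every orbit in that complement. There
is $R$ such that $|Q(v)|\geq4$ for all $H$-geodesics and all $v$ based in $C$
with $\|v\|\geq R$. Add to $W_\theta$ the orbits of finitely many rational
vectors based in $C$, with lengths in $[R,2R]$, so that different orbits have
different base points. The vectors based in $C$ then have lengths bounded
independently of this choice. So if the new base points are dense enough, and
$\theta^*$ is small, any two vectors with adjacent base points satisfy
$|\det(v,v')|<1$.

Let $P_0$ be the convex hull of all the base points. It is an $H$-invariant
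ideal polygon, with finitely many sides modulo $H$, and each vertex carries a
vector, determined up to sign. For a side with end vectors $v,v'$ choose the
signs so that their cone corresponds to the arc beyond the side. By {\it
attaching a triangle} to the side we mean adding the vertex with vector
$(v+v')/|\det(v,v')|$. Both new sides then have $|\det|=1$.

Attach a triangle to every side of $P_0$, and call the result $P_1$. If $v$ is
a vertex vector and $\gamma$ leaves every finite subset of $H$, then
$\|\gamma v\|\to\infty$ and the base point of $\gamma v$ approaches the limit
set. Hence there is $\delta>0$ such that $|\det(v,v')|\geq\delta$ for any two
distinct vertices of $P_1$, uniformly for $\theta\leq\theta^*$ if $\theta^*$
is small. Fix an integer $L\geq2/\delta$ and repeat $L$ more times the
operation of attaching a triangle to every side. Call the result $P_2$.

All sides of the surface $H\backslash P_2$ have $|\det|=1$. So any two of them
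can be glued, compatibly with the orientation, by an element of
$SL(2,\Q(\theta))$ that matches the end vectors up to sign. Glue pairs of
sides on different boundary components until one component is left. Attach
further triangles until the number of sides is a multiple of $4$, and glue
these in the usual pattern $xyx^{-1}y^{-1}\cdots$. All vertices are now
identified. The gluings match the horoballs, so the holonomy around the vertex
is parabolic and the hyperbolic structure is complete (cf.\ \cite{P}). This
defines $\Gamma_\theta$, and the vertex vectors of the developed tiling of
$\H$ form one orbit $V_\theta$. Attaching four more triangles before the last
step raises the genus by one, so all large $g$ occur.

i) The plane is tiled by translates of $P_0$ and by triangles, and all their
sides have $|\det|\leq1$. A geodesic with $\inf_{V_\theta}|Q|>1$ does not end
at a vertex, and by (\ref{cross}) it crosses no side. Hence it lies in a
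translate of $P_0$ and has its endpoints in the corresponding translate of the
limit set.

ii) Let $\rho=\min\{1,\inf_{W_\theta}\phi\}$. At the vertices of $P_1$ not
belonging to $W_\theta$ we have $\phi\geq2\rho$, by the choice of $R$ and by
(\ref{concave}). Now tile the plane by the translates of $P_1$ and the
remaining triangles, and proceed outwards from $P_1$, one tile at a time. We
show inductively that $\phi\geq2\rho$ at every new vertex.

Suppose that a tile is entered through a side with end vectors $v,v'$. Each
new vertex has a vector $v''=xv+x'v'$, with $x=|\det(v'',v')|$ and
$x'=|\det(v'',v)|$, and (\ref{concave}) applies. If the tile is a triangle
then $x=x'=1$. Thus $\phi(v'')\geq\phi(v)+\phi(v')\geq2\rho$, and the sum of
$\phi$ over the ends of either exit side is at least
$\phi(v)+\phi(v')+\rho$. If the tile is a translate of $P_1$ then it is
immediately preceded by at least $L$ triangles, so
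$\phi(v)+\phi(v')\geq L\rho$. Since $x,x'\geq\delta$ we get
$\phi(v'')\geq\delta L\rho\geq2\rho$. This proves the proposition. \qed

\section{Schottky groups and continued fraction expansions}

Throughout the rest of the paper $B=1000$, and a {\it square} is the square of
a positive rational number.

Consider a finite connected directed graph, with at least one edge, whose
vertices $u$ carry signs $\eps_u$ which are opposite at the two ends of each
edge. Let each vertex have an arithmetic progression
$I_u=\{j_u,j_u+d_u,j_u+2d_u,\dots\}$ of integers, where $1\leq j_u\leq d_u$.
Unless stated otherwise $I_u$ consists of all positive integers. Let each edge
$e$ have positive rational parameters $\alpha_e,\beta_e$ and a square $s_e$.
We call $\alpha_e$ an {\it entrance parameter} of the terminal vertex of $e$,
and $\beta_e$ an {\it exit parameter} of its initial vertex. We require that
\begin{equation}\label{long}
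s_e^2\alpha_e\beta_e>B^2,\qquad\mbox{and}\qquad
\alpha_e\beta_{e'}>B^2\ \mbox{ if $e'$ begins where $e$ ends.}
\end{equation}
We also require that any two entrance parameters of one vertex, and any two
exit parameters of one vertex, differ by a factor greater than $B^2$.

Let $\lambda$ be a large square integer. For each vertex $u$ take the cylinder
$\H/\langle z\mapsto\lambda^{d_u}z\rangle$. Remove from it the half-disc
$|z-\eps_u\alpha_e|<\alpha_e/100$ for each edge $e$ ending at $u$, and the
half-disc $|\lambda^{j_u}/z-\eps_u\beta_e|<\beta_e/100$ for each edge $e$
beginning at $u$. For each edge $e$, from $u$ to $u'$, take the band
$$\Big\{\zeta\in\H\ \Big|\ \frac{100}{s_e\beta_e}\leq|\zeta|\leq
\frac{s_e\alpha_e}{100}\Big\},$$
and glue its two sides to the boundaries of the corresponding half-discs by
\begin{equation}\label{glue}
\frac{\lambda^{j_u}}z=\eps_u\beta_e+\frac1{s_e\zeta}\quad\mbox{at }u,\qquad
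z=\eps_{u'}\alpha_e+\frac\zeta{s_e}\quad\mbox{at }u'.
\end{equation}

For large $\lambda$ the regions $y/100\leq|z|\leq100y$, where $y$ runs over
the numbers $\alpha_e$ and $\lambda^{j_u}/\beta_e$ belonging to $u$, are
disjoint in the cylinder of $u$. Going once round the cylinder in the
direction of increasing $|z|$, one meets first all the entrances and then all
the exits. With its half-disc removed each such region is isometric to
$$Z=\{z\in\H\mid 1/100\leq|z|\leq100,\ |z-1|\geq1/100\}.$$
The surface is thus made of finitely many {\it pieces}, each a band or a copy
of $Z$, bounded by geodesics with disjoint closures. It is therefore
$H\backslash\H$ for a Schottky group $H$, and the $H$-geodesics correspond,
modulo $H$, to the doubly infinite sequences of adjacent pieces without
backtracking. Since $\lambda$ and the $s_e$ are squares, all changes of
coordinates belong to $SL(2,\Q)$. In particular $H\subset SL(2,\Q)$, and it
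makes sense to speak of rational horoballs on the surface.

An {\it itinerary} is a sequence $(e_i,n_i)_{i\in\Z}$ in which the $e_i$ form
a directed path and $n_i\in I_{u_i}$, where $u_i$ is the initial vertex of
$e_i$. We write $\alpha_i,\beta_i,s_i$ for the parameters of $e_i$. The
itinerary determines an $H$-geodesic, which runs through the bands of the
$e_i$ in turn. In a suitable lift of the coordinate of $u_i$ it arrives
through the half-disc about $\eps_{u_i}\alpha_{i-1}$ and leaves through the
one about $\eps_{u_i}\lambda^{n_i}/\beta_i$. We call $n_i$ the {\it counter}
at $u_i$. If the itinerary is periodic the geodesic is closed.

In the coordinate $\zeta$ of $e_i$ write the forward and backward endpoints of
the geodesic as $\eps_{u_{i+1}}X_i$ and $-\eps_{u_{i+1}}/Y_i$. In statements
about itineraries $o(1)$ denotes a quantity tending to $0$ as
$\lambda\to\infty$, uniformly over all itineraries, with the graph and its
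parameters held fixed.

\begin{proposition}\label{expansion}
For every itinerary we have
\begin{equation}\label{cf}
\frac{X_i}{s_i}=-\alpha_i+
\frac{\lambda^{n_{i+1}}}{\beta_{i+1}-\dfrac1{s_{i+1}X_{i+1}}},\qquad
\frac{Y_i}{s_i}=-\beta_i+
\frac{\lambda^{n_i}}{\alpha_{i-1}-\dfrac1{s_{i-1}Y_{i-1}}},
\end{equation}
and consequently
\begin{equation}\label{size}
X_i=(1+o(1))\frac{s_i\lambda^{n_{i+1}}}{\beta_{i+1}},\qquad
Y_i=(1+o(1))\frac{s_i\lambda^{n_i}}{\alpha_{i-1}}.
\end{equation}
\end{proposition}

\proof The identities (\ref{cf}) are (\ref{glue}) applied to the two
endpoints, taking into account that the signs alternate. The geodesic crosses
the band of $e_i$, so $|X_i|\geq s_i\alpha_i/100$ and
$|Y_i|\geq s_i\beta_i/100$. By (\ref{long}) this gives
$|1/(s_iX_i)|<\beta_i/2$ and $|1/(s_iY_i)|<\alpha_i/2$. As all counters are at
least $1$, (\ref{cf}) shows that $X_i,Y_i\to+\infty$ uniformly. Using
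(\ref{cf}) again we get (\ref{size}). \qed

\medskip
We now place rational horoballs of three kinds on the surface. Each lies
inside a single piece, so it can meet only geodesics passing through that
piece.

(a) The horoball with base point $\frac12$ and radius $\frac38$ lies in $Z$.
A geodesic crossing both small sides of $Z$ passes through a point
$\frac12+iy$ with $|y-\frac12|<\frac1{50}$, which is in the interior of the
horoball. On a geodesic crossing the large side and a small side, the points
of $Z$ with imaginary part at most $1$ have real part within $\frac1{25}$ of
$0$ or $1$, so they stay away from the horoball. In each copy of $Z$ we put a
rational horoball so close to this one that it still meets the geodesics of
the first sort and misses those of the second.

(b) In the cylinder of each vertex $u$ we put the horoball with base point
$-\eps_uw$ and radius $w$, where the square $w$ is chosen so that it lies in
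the long band between the entrances and the exits. It is tangent to the core
geodesic of the cylinder.

(c) Some edges $e$, from $u$ to $u'$, are given a {\it gate}. This is a pair
$(w,w')$ of squares, independent of $\lambda$, such that
\begin{equation}\label{range}
\frac B{s_e\beta_e}<w\leq w'<\frac{s_e\alpha_e}B.
\end{equation}
In the band of $e$ we then put a {\it lower} horoball, with base point
$\eps_{u'}w$ and radius $w$, and an {\it upper} horoball, with base point
$-\eps_{u'}w'$ and radius $w'$.

Let $W$ be the set of vectors of all lifts of these horoballs. If $e_i$ has a
gate, a direct computation gives the values of $|Q|$ at its lower and upper
horoballs as
\begin{equation}\label{gate}
q_+=1+\frac{X_i-w^2Y_i-2w}{w(X_iY_i+1)},\qquad
q_-=1+\frac{w'^2Y_i-2w'-X_i}{w'(X_iY_i+1)}.
\end{equation}
We say that the itinerary {\it passes} the gate at $e_i$ if $q_+>1$ and
$q_->1$.

\begin{proposition}\label{coding}
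For all sufficiently large $\lambda$ the following holds:

i) the core geodesic of each cylinder satisfies $\inf_W|Q|=1$;

ii) an $H$-geodesic at positive distance from the horoballs of kinds (a) and
(b), suitably oriented, has an itinerary, and its counters are bounded;

iii) the geodesic of any itinerary misses the horoballs of kinds (a) and (b);

iv) if an itinerary passes a gate at $e_i$ then $n_i=n_{i+1}$; when
$n_i=n_{i+1}$ we have $q_+>1$ if $w^2<\alpha_{i-1}/\beta_{i+1}$, and $q_->1$
if $w'^2>\alpha_{i-1}/\beta_{i+1}$.
\end{proposition}

\proof i) The core misses the horoballs (a), touches a horoball (b), and does
not enter the band of any edge.

ii) The geodesic crosses the large side of each copy of $Z$ that it meets. So
with one of its two orientations it always moves in the direction of
increasing $|z|$ or $|\zeta|$. If it stayed in one cylinder for arbitrarily
long times, it would come arbitrarily close to the core along a whole turn,
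and hence to a horoball (b). Both assertions follow.

iii) For (a) this is clear. In the coordinate of $u_i$ the endpoints are
$\eps_{u_i}(\alpha_{i-1}+o(1))$ and
$\eps_{u_i}\lambda^{n_i}/(\beta_i+o(1))$. Thus the geodesic lies strictly on
one side of the imaginary axis, while the lifts of the horoball (b) of this
cylinder lie on the other side.

iv) By (\ref{size}) we have
$X_i/Y_i=(1+o(1))\lambda^{n_{i+1}-n_i}\alpha_{i-1}/\beta_{i+1}$ and
$1/Y_i=o(1)$. The assertion now follows from (\ref{gate}). \qed

\begin{remark}\label{plain}{\rm
Call an edge $e$ {\it plain} if it has a gate with
$w^2<\alpha_{e^-}/\beta_{e^+}<w'^2$ for all edges $e^-$ that can precede it
and all edges $e^+$ that can follow it. Its gate is passed exactly when the
counters at its two ends are equal. Whatever the entrance and exit parameters
are, an edge can be made plain: we choose $w$ small, $w'$ large, and then
$s_e$ so large that (\ref{range}) holds. This also secures the first
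inequality in (\ref{long}).
}\end{remark}

\section{Multiplication of the counter}

By a {\it string} of length $J$ we mean a sequence
$\p=(a_1,b_1;\dots;a_J,b_J)$ of positive real numbers such that
\begin{equation}\label{string}
a_ib_i>B^2\quad(1\leq i\leq J),\qquad
\frac B{b_i}<\sqrt{\frac{a_i}{b_{i+1}}}<\frac{a_{i+1}}B\quad(1\leq i<J).
\end{equation}
These conditions are open, and they hold when all entries equal $2B$. A
rational string describes a directed path of $J$ vertices, the $i$th of which
has the single entrance parameter $a_i$ and the single exit parameter $b_i$,
with $s_e=1$ on the $J-1$ inner edges. By (\ref{string}) the conditions
(\ref{long}) hold along the path, and each inner edge can be given a gate
making it plain.

The reversed sequence $\overline\p=(b_J,a_J;\dots;b_1,a_1)$ is again a string,
and so is $\sigma\p=(\sigma a_1,b_1/\sigma;\dots;\sigma a_J,b_J/\sigma)$ for
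any $\sigma>0$. Define the continued fraction $F_\p(N,t)=F_1$ by
$$F_J=-a_J+\frac N{b_J-t},\qquad
F_i=-a_i+\frac N{b_i-1/F_{i+1}}\quad(1\leq i<J).$$
Then $F_{\sigma\p}(N,t/\sigma)=\sigma F_\p(N,t)$. Also, as $N\to\infty$ and
$t,t'\to0$,
\begin{equation}\label{sensitive}
F_\p(N,t)-F_\p(N,t')=(\kappa_\p+o(1))N^{2-J}(t-t'),
\quad\mbox{where }\kappa_\p\neq0.
\end{equation}
Indeed, with primes marking the values at $t'$, we have $F_i,F_i'\sim N/b_i$
and $F_J-F_J'\sim N(t-t')/b_J^2$, and
$$F_i-F_i'=-\frac{N(F_{i+1}-F_{i+1}')}{(b_iF_{i+1}-1)(b_iF_{i+1}'-1)}.$$

We shall need a longer fraction that imitates a given one to a high order. By
the first $K$ coefficients of a Laurent series $c_0N+c_1+c_2N^{-1}+\cdots$ we
mean $c_0,\dots,c_{K-1}$.

\begin{proposition}\label{imitate}
Let $J\geq r\geq1$, $K=J+r$, and let $\p$ be a rational string of length $J$.
For every sufficiently small rational $\tau>0$ there is a rational string $\q$
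of length $K$ such that
$$F_\q(N,0)=F_\p(N,\tau N^{-r})+O(N^{1-K})\quad\mbox{as }N\to\infty.$$
\end{proposition}

\proof We first show that the map sending a string of length $J$ to the first
$2J$ coefficients of $F=F_\p(N,0)$ has invertible differential. The argument
is the one used for the uniqueness of Pad\'e approximants. By induction
$F=P/R$, where $P$ and $R$ are polynomials in $N$ of exact degrees $J$ and
$J-1$, with coefficients polynomial in $\p$. Let a dot denote the derivative
along a vector in the kernel of the differential. Then
$$\dot F=(\dot PR-P\dot R)/R^2=O(N^{1-2J}).$$
As $\deg R^2=2J-2$ the numerator vanishes, and $\dot F=0$. Since $a_1=-F(0)$
and $1/b_1=\lim F/N$, we get $\dot a_1=\dot b_1=0$, and then $\dot F_2=0$.
Repeating the last step we find that the vector is zero.

Next we find a real string $\q$ that satisfies the assertion for $\tau=0$. Let
$\mathbf r$ be the string of length $r$ with all entries $2B$, and let
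$G(N)=F_{\mathbf r}(N,0)$. The first $K$ coefficients of
$F_{\p'}(N,\eta/G(N))$ are smooth functions of $(\p',\eta)$ near $(\p,0)$, and
$K\leq2J$. By the implicit function theorem, for small $\eta>0$ they agree
with those of $F_\p(N,0)$ for some $\p'$, with $\p'\to\p$ as $\eta\to0$. Let
$\q$ be $\p'$ followed by $\eta^{-1}\mathbf r$. Then
$F_\q(N,0)=F_{\p'}(N,\eta/G(N))$. At the joint, (\ref{string}) reads
$B/b_J'<\sqrt{a_J'/(2B\eta)}<2/\eta$, which holds for small $\eta$. So $\q$ is
a string.

Finally we perturb it. Given a Laurent series $\Theta_1$ as above and numbers
$A_1,\dots,A_K$, define successively
$$B_i=\lim_{N\to\infty}\frac N{\Theta_i}\quad(i\leq K),\qquad
\frac1{\Theta_{i+1}}=B_i-\frac N{\Theta_i+A_i}\quad(i<K).$$
The $B_i$ are rational functions, over $\Q$, of the $A_i$ and the first $K$
coefficients of $\Theta_1$. When these data are those of the real string $\q$,
the procedure returns its entries $b_i$. All leading coefficients that are
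inverted are then nonzero, so the functions are regular there. Now take
$\Theta_1=F_\p(N,\tau N^{-r})$ with $\tau$ small and rational, and take the
$A_i$ rational and close to the entries $a_i$ of $\q$. Then
$\q'=(A_1,B_1;\dots;A_K,B_K)$ is rational and close to $\q$, so it is a
string. By construction $\Theta_1=F_{\q'}(N,t)$ with
$t=B_K-N/(\Theta_K+A_K)=O(1/N)$. By (\ref{sensitive}), $\q'$ has the required
property. \qed

\begin{proposition}\label{multiply}
For every integer $r\geq2$ there is a directed path of vertices
$u_1,\dots,u_{M+1}$, each with one entrance and one exit parameter, with
$s_e=1$ on the inner edges and with gates on some of them, having the
following property. In any graph containing the path, for all sufficiently
large $\lambda$, an itinerary running along it passes these gates if and only
if the counters are $n,\dots,n,rn$ for some $n$. There is also such a path for
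the pattern $rn,n,\dots,n$.
\end{proposition}

\proof We begin with a way of extending a rational string
$\p=(a_1,b_1;\dots)$ of length $J\geq r$ to the left. Choose a small $\tau$
and $\q=(a_1',b_1';\dots)$ as in Proposition~\ref{imitate}. Comparing leading
coefficients gives $b_1'=b_1$. Choose a sign $\pm$ and a small square $w$, and
let $\q^\pm$ be $\q$ with $a_1'$ replaced by $a_1'\pm2w$. Let $\p^*$ be
$\overline{w^{-2}\q^\pm}$ followed by $\p$.

The edge $e$ at the joint has $\alpha_e=a_1$ and $\beta_e=(a_1'\pm2w)/w^2$.
The entrance parameter before it is $w^2b_1$ and the exit parameter after it
is $b_1$, and their ratio is $w^2$. For small $w$ we have $B/\beta_e<w/4$ and
$4w<\alpha_e/B$. So $\p^*$ is a string. We give $e$ the gate $(w,4w)$ if the
sign is $+$, and the gate $(w/4,w)$ if it is $-$.

Suppose that an itinerary has the same counter $n$ at all vertices of $\p^*$,
and put $N=\lambda^n$. Let $t=o(1)$ be the value of $1/(s_iX_i)$ at the edge
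by which it leaves the last vertex. By (\ref{cf}), at $e$ we have
$$X=F_\p(N,t),\qquad w^2Y=F_\q(N,t')\mp2w,\quad\mbox{with }t'=o(1).$$
Put $\Delta=F_\p(N,t)-F_\q(N,t')=X-w^2Y\mp2w$. By (\ref{gate}) and
Proposition~\ref{coding}(iv), the gate is passed if and only if $\pm\Delta>0$.
Applying (\ref{sensitive}) to both $\p$ and $\q$, and using the choice of
$\q$, we get
\begin{equation}\label{delta}
\Delta=N^{2-K}\big((\kappa_\p+o(1))(tN^r-\tau)+o(1)\big).
\end{equation}
Thus, as long as $tN^r$ stays away from $\tau$, the gate imposes the condition
$tN^r<\tau$ or the condition $tN^r>\tau$, whichever we wish, according to the
choice of sign.

Now start with the string of length $r$ with all entries $2B$. Extend it, with
$\tau=\tau_1$, so as to impose $tN^r<\tau_1$. Extend the resulting string once
more, with $\tau=\tau_2<\tau_1$, so as to impose $tN^r>\tau_2$. The last
vertex is unchanged, so $t$ is the same in both conditions. Let
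$u_1,\dots,u_M$ be the path of the final string, and make all its other inner
edges plain. Add a vertex $u_{M+1}$, joined to $u_M$ by an edge with $s_e=1$
and no gate. Give it a rational exit parameter $\tau_0\in(\tau_2,\tau_1)$ and
an entrance parameter large enough for (\ref{long}).

By Proposition~\ref{coding}(iv) an itinerary passing the gates has the same
counter $n$ at $u_1,\dots,u_M$. Assume this, and let $n'$ be the counter at
$u_{M+1}$. The plain gates are then passed, and (\ref{size}) gives
$$tN^r=(\tau_0+o(1))\lambda^{rn-n'}.$$
For large $\lambda$ this stays away from $\tau_1$ and $\tau_2$, and it lies
between them exactly when $n'=rn$. This proves the first assertion.

The formulae (\ref{cf}) are symmetric under reversing the path and exchanging
$\alpha$ with $\beta$ and $X$ with $Y$. By (\ref{gate}), this exchange turns
the condition for passing the gate $(w,w')$ into the condition for passing
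$(1/w',1/w)$, and it preserves (\ref{range}). The reversed path therefore
gives the second assertion. \qed

\section{Register machines and Hurwitz constants}

A register machine has registers $R_1,\dots,R_l$ holding nonnegative integers,
and finitely many instructions. One of them is the halting instruction. Each
of the others has the form ``add $1$ to $R_j$ and go to $A$'', or the form
``if $R_j=0$ go to $A$, and otherwise subtract $1$ from $R_j$ and go to
$A'$''. For every recursively enumerable set $E$ there is such a machine
which, started with $k$ in $R_1$ and $0$ in the other registers, halts if and
only if $k\in E$ (see \cite{Mi}). We fix one. We may assume that the initial
instruction is not the halting one, and that every instruction other than the
halting one can be reached from it in the flow chart.

Let $2=p_1<\dots<p_l<p$ be primes. The contents of the registers will be
represented by a counter $p_1^{R_1}\cdots p_l^{R_l}p^T$, where $T$ serves as a
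clock. We build a graph with one vertex for each instruction, joined by the
following directed paths.

For an addition to $R_j$ we use a path through a copy of the path of
Proposition~\ref{multiply} that multiplies the counter by $pp_j$. For a
subtraction from $R_j$ we use a path that first divides by $p_j$ and then
multiplies by $p$; it can be passed only when $p_j$ divides the counter. For
the alternative $R_j=0$ we use $p_j-1$ parallel paths. The $i$th of these goes
through a vertex with $I_u=\{i,i+p_j,\dots\}$ and then multiplies by $p$.
Each of these paths increases the counter.

We also add a path from the halting instruction to the initial one, through
two consecutive new vertices $u$ and $u'$. The edge $e_*$ from $u$ to $u'$ has
$\alpha_{e_*}=\beta_{e_*}=B^3$, $s_{e_*}=1$ and the gate $(1,1)$. The entrance
parameter of $u$ is $2$ and the exit parameter of $u'$ is $1$.

By inserting a vertex where needed we give all these paths even length, so
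that the signs $\eps_u$ can be chosen. For the entrance and exit parameters
not yet specified we take distinct positive powers of $B^3$. All edges other
than $e_*$ and the inner edges of the paths from Proposition~\ref{multiply}
are made plain as in Remark~\ref{plain}.

Let $H$ and $W$ be as in \S3. For $0\leq\theta\leq1/\lambda$ let $W_\theta$ be
obtained from $W$ by multiplying the vectors of the lower and upper horoballs
of $e_*$ by $1+\theta$ and $1-\theta/4$ respectively. From now on, passing the
gate at $e_*$ refers to these modified horoballs, which still lie in the band
of $e_*$.

\begin{proposition}\label{input}
Let $\lambda$ be sufficiently large, and let an itinerary run through $e_*$
with counters $n$ at $u$ and $n'$ at $u'$.

i) If $\theta=\lambda^{-\nu}$, with $\nu$ a positive integer, the gate is
passed if and only if $n>n'=\nu$.

ii) If $\theta=0$ the gate is not passed; if also $n>n'$ then
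$1-2\lambda^{-n'}<q_+<1<q_-$.
\end{proposition}

\proof By (\ref{size}), at $e_*$ we have $X=(1+o(1))\lambda^{n'}$ and
$Y=(\frac12+o(1))\lambda^n$. In particular $X/Y$ stays away from $1$. Hence
(\ref{gate}) gives
$$q_\pm=1\mp(1+o(1))\omega,\quad\mbox{where }
\omega=\lambda^{-n'}-2\lambda^{-n}.$$
If $n\leq n'$ then $\omega<0$, and if $n>n'$ then
$\omega=(1+o(1))\lambda^{-n'}$. This proves (ii). The modified gate is passed
when $(1+\theta)^2q_+>1$ and $(1-\theta/4)^2q_->1$, that is, when
$(\frac12+o(1))\theta<\omega<(2+o(1))\theta$. This proves (i). \qed

\bigskip
\noindent{\it Proof of Theorem~\ref{main}}: Fix $\lambda$ so large that all
the preceding propositions apply to our graph. For large $g$ let
$\Gamma_\theta$, $V_\theta$ and $\theta^*$ be given by
Proposition~\ref{closing}. After conjugating by an element of
$SL(2,\Q(\theta))$ we may assume that $V_\theta$ is the orbit of $(1,0)$.
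Choose an integer $T\geq0$ such that $\Lambda=\lambda^{p^T}\geq1/\theta^*$.
Let $\theta=\theta_k$, so that $\theta=\lambda^{-\nu}$ with $\nu=2^kp^T$. This
counter represents the initial contents of the registers for the input $k$.

By Propositions~\ref{coding}(i) and \ref{closing}(ii) the core of a cylinder
has $m(Q)=1$. Hence $h(\Gamma_\theta)\geq1$, by
Proposition~\ref{lagrange}(i).

Suppose that $k\in E$. Start at the initial instruction with the counter
$\nu$, follow the computation to the halting instruction, where the counter
exceeds $\nu$, and return through $e_*$ with the counter $\nu$. Repeating this
gives a periodic itinerary. It passes all its gates, by Remark~\ref{plain} and
Propositions~\ref{multiply} and \ref{input}(i). With
Proposition~\ref{coding}(iii) this shows that its geodesic misses all the
horoballs of $W_\theta$. The geodesic is closed, so it is at positive distance
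from them, and $\inf_{W_\theta}|Q|>1$. By Proposition~\ref{closing}(ii) we get
$m(Q)>1$, and hence $h(\Gamma_\theta)>1$.

Conversely suppose that $h(\Gamma_\theta)>1$. By
Propositions~\ref{lagrange}(ii) and \ref{closing}(i) there is an $H$-geodesic
with $\inf_{W_\theta}|Q|>1$. By Proposition~\ref{coding}(ii) it has an
itinerary with bounded counters, and this itinerary passes all its gates.
Since each instruction increases the counter, the itinerary runs through $e_*$
infinitely often. After each such passage the counter is $\nu$, by
Proposition~\ref{input}(i). So between two successive passages the itinerary
follows the computation with input $k$ and reaches the halting instruction.
Thus $k\in E$. This proves (i) and (ii).

For the last assertion take $E$ not recursive. For fixed $g$ the integer
$\Lambda$ and the matrices are fixed finite data, so generators of
$\Gamma_{\theta_k}$ can be computed from $k$. An algorithm as in the statement
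would therefore decide membership in $E$. \qed

\medskip
The limiting member of the family gives the example mentioned in \S1.

\begin{corollary}\label{nonisolated}
For every sufficiently large $g$ there is a group $\Gamma\subset SL(2,\Q)$,
uniformizing a once-punctured surface of genus $g$, whose Hurwitz constant is
an accumulation point of its Lagrange spectrum.
\end{corollary}

\proof Take $E$ infinite and $\Gamma=\Gamma_0$. By Proposition~\ref{input}(ii)
no itinerary passes the gate at $e_*$, so the preceding proof gives
$h(\Gamma)=1$. For $k\in E$ consider the closed geodesic constructed there,
with $\nu=2^kp^T$. It misses all horoballs of $W$ except the lower one of
$e_*$. Propositions~\ref{input}(ii) and \ref{closing}(ii) give
$1-2\lambda^{-\nu}<m(Q)<1$. By Proposition~\ref{lagrange}(i) these numbers
belong to the Lagrange spectrum, and they tend to $1$. \qed

\end{document}
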